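\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\h}{\mathfrak h}
\newcommand{\Mb}{\overline M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\Up}{\Upsilon}
\newcommand{\fm}[1]{[\![#1]\!]}
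\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\cor}[1]{\langle\!\langle#1\rangle\!\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{Gromov--Witten classes of flips in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_-\dashrightarrow X_+$ be any flip of smooth projective varieties, or more generally a minimal model program with ample scaling whose two ends are smooth. We prove that the Gromov--Witten theory of $X_+$ is a direct summand of that of $X_-$, in all genera and at the level of Chow groups. For a simple VGIT flip with wall $S$, we identify the complement with copies of the theory of $S$. The decomposition theorem of Gu, Yu and Yu for these flips is the genus-zero cohomological part of this statement.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

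\section{Introduction}

Gu, Yu and Yu \cite[Theorem 1.2]{GYY} considered a simple VGIT wall-crossing $X_-\dashrightarrow X_+$, whose exceptional loci are $\PP^{r_\pm-1}$-bundles over a wall $S$. For $r_+<r_-$, they decomposed the quantum $D$-module of $X_-$ into that of $X_+$ and $r_--r_+$ copies of that of $S$. We lift this decomposition to all genera and to Chow groups. We also show that, in this strong form, $X_+$ splits off without any hypothesis on the exceptional loci.

We first describe the birational maps that we allow and state the results. We then discuss earlier work and explain the proof.

\subsection{Flips and their Gromov--Witten classes}
For a smooth complex projective variety $X$, the virtual classes of stable maps push forward to cycles
\[
\Om^X_{\tau,g,n}\in \CH(\Mb_{g,n}\times X^n)\fm{Q,\tau}.
\]
They form a cohomological field theory on the Chow motive $\h(X)$. Givental's group acts on such theories. A symplectic isomorphism $\Psi(z)$ gives a sum $\Psi^*\Om$ over stable graphs, and a vector $v(z)$ gives a translation $\Om^{[v]}$. The formulas are recalled in Section~\ref{s:prelim}.

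\begin{definition}\label{d:neg}
Let $f\colon X_-\dashrightarrow X_+$ be a birational map of smooth projective varieties whose inverse contracts no divisor, and let $H$ be an ample divisor on $X_-$. We call $f$ \emph{$H$-negative} if the following holds for all $t$ in a nonempty open interval of positive numbers: $f_*(H+tK_{X_-})$ is ample, and on a common resolution the pullback of $H+tK_{X_-}$ minus the pullback of $f_*(H+tK_{X_-})$ is effective.
\end{definition}

This is the situation of the minimal model program with scaling of $H$ \cite{BCHM}. The intermediate models may be singular.

\begin{example}\label{e:flip}
Let $f$ be a flip over a projective variety $X_0$, so that $-K_{X_-}$ and $K_{X_+}$ are ample over $X_0$. By the negativity lemma, $f$ is $H$-negative for $H=-K_{X_-}+N\omega$, where $\omega$ is pulled back from an ample class on $X_0$ and $N\gg0$. This covers VGIT flips between smooth projective quotients, with arbitrary stabilizers on the wall. Every birational morphism of smooth projective varieties, and every map to a smooth canonical model, is also $H$-negative for suitable $H$.
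\end{example}

\subsection{Decomposition of Gromov--Witten classes}
Give $Q^\beta$ the degree $c_1(X_-)\cdot\beta$. Let $\Lambda_H$ be the ring of finite sums of homogeneous series $\sum a_\beta Q^\beta$, with $\beta\in N_1(X_-)$, $a_\beta\in\C$ and $H\cdot\beta\to\infty$. We map the Novikov variables of $X_+$ to $\Lambda_H$ by the injection $N_1(X_+)\to N_1(X_-)$ dual to the strict transform of divisors.

\begin{theorem}\label{t:A}
Let $f\colon X_-\dashrightarrow X_+$ be $H$-negative. Over $\Lambda_H\fm\tau$ there are a formal change of variables $\tau_+(\tau)$, a motive $\mathfrak m$ carrying classes $\Om'_{g,n}$, and a symplectic isomorphism
\[
\Psi=(\Psi_+,\Psi')\colon \h(X_-)\fm z\longrightarrow(\h(X_+)\oplus\mathfrak m)\fm z
\]
such that, for all $g$ and $n$,
\[
\Om^{X_-}_\tau=\Psi^*\Big(\big(\Om^{X_+}_{\tau_+}\big)^{[\Psi_+1]}\oplus\Om'\Big)
\quad\text{in }\CH(\Mb_{g,n}\times X_-^n).
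\]
The correspondence $\Psi_+$ is homogeneous of degree zero and intertwines the quantum connections.
\end{theorem}

At $\tau=0$, the series $\Psi_+1-1$, and the series $\tau_+$ modulo the unit class, involve only monomials of positive degree with respect to some $H+tK_{X_-}$ as in Definition~\ref{d:neg}. Hence the right-hand side converges.

\begin{theorem}\label{t:B}
Let $X_-\dashrightarrow X_+$ be a simple VGIT wall-crossing with wall $S$ and $c=r_--r_+>0$. Let $a$ be the class of a contracted line in $X_-$. Put $q=Q^a$, and let $u_1,\dots,u_c$ be the roots of $u^c=(-1)^{r_+}q$. There are an invertible formal change of variables $\tau\mapsto(\tau_+,\zeta_1,\dots,\zeta_c)$ and a symplectic isomorphism
\[
\Psi=(\Psi_+,\Psi_1,\dots,\Psi_c)\colon\h(X_-)\fm z\longrightarrow\big(\h(X_+)\oplus\h(S)^{\oplus c}\big)\fm z,
\]
intertwining the quantum connections, such that for all $g$ and $n$
\[
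\Om^{X_-}_\tau=\Psi^*\Big(\big(\Om^{X_+}_{\tau_+}\big)^{[\Psi_+1]}\oplus\bigoplus_{j=1}^c\big(\Om^S_{\zeta_j}\big)^{[\Psi_j1]}\Big).
\]
The data are homogeneous and are defined over $\Lambda_H[q^{1/2c}]$, with $H$ as in Example~\ref{e:flip}. Only monomials in $\mathrm{NE}(X_-)+\frac1{2c}\Z a$ occur. The Novikov variables of the $j$-th copy of $S$ are given by \eqref{e:chiS} with $u=u_j$.
\end{theorem}

\begin{corollary}\label{c:cons}
Let $f$ be $H$-negative.
\begin{enumerate}
\item The quantum Chow ring of $X_+$ at $\tau_+(\tau)$ is a direct factor of that of $X_-$ at $\tau$. The quantum $D$-module of $X_+$, pulled back by $\tau_+$, is an orthogonal summand of that of $X_-$, cut out by algebraic correspondences.
\item Suppose the Gromov--Witten classes of $X_-$ lie in $R^*(\Mb_{g,n})\otimes\CH(X_-^n)$ for all $g,n$, where $R^*$ is the tautological ring. Then the same is true for $X_+$. The analogous statement holds in cohomology.
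\end{enumerate}
\end{corollary}

\begin{remark}
We identify the complement $\Om'$ only for simple wall-crossings. We do not treat flops, which require analytic continuation in a variable of degree zero, and we do not treat orbifolds.
\end{remark}

\subsection{Earlier work}
In genus zero and in cohomology, decompositions were proved for projective bundles by Iritani--Koto \cite{IK}, for blowups by Iritani \cite{I2}, and for simple wall-crossings in \cite{GYY}. Shen--Shoemaker \cite{SS} treated the extremal quantum cohomology of standard flips. Iritani \cite{I3} showed that the blowup decomposition preserves Hodge classes and algebraic classes. In higher genus, Iwao--Lee--Lin--Wang \cite{ILLW} proved invariance under simple flops.

Coates--Givental--Tseng \cite{CGT} wrote the localization formula for toric bundles as a Givental action. The preprint \cite{OA} adapts this to $\PP(E\oplus\cO)$, and moves Virasoro constraints from one fixed component to the other by monodromy in the Novikov variable. That argument is the closest precedent for our method.

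\subsection{Proof strategy of the main results}
As in \cite{Th,Wl,GYY}, we realize $X_\mp$ as the source and the sink of a smooth projective $\C^*$-variety $W$. Virtual localization exhibits the twisted theory of each fixed component as a summand of the equivariant theory of $W$. Let $\la$ be the equivariant parameter and $y$ the Novikov variable of a general orbit. We show that the summand $X_+$ depends algebraically on $y$, with branching along $\la^2+4y=0$. The theory of $W$ does not branch, so the Galois conjugate of this summand is a second copy of $X_+$. This copy lies inside the summand $X_-$, and letting $\la\to\infty$ removes the twists. The copies of $S$ are obtained in the same way, from the conjugates of the summand $S$.

For a general flip, $W$ is obtained by resolving singularities. The main difficulty is then caused by curves of negative degree on the exceptional divisors. We choose a point of the Givental cone of $W$ at which such curves do not contribute on $X_\pm$. The discrepancies then bound the remaining contributions. A similar use of positivity appears in McLean's work \cite{Mc}.

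\subsection{Outline}
Section~\ref{s:prelim} fixes notation, and Section~\ref{s:charts} develops the formal properties of summands. Section~\ref{s:loc} treats localization. Section~\ref{s:lef} proves a Lefschetz lemma, which is used in Section~\ref{s:master} to construct the special point of the cone. Theorem~\ref{t:A} is proved in Section~\ref{s:A} and Theorem~\ref{t:B} in Section~\ref{s:B}.

\section{Preliminaries}\label{s:prelim}
In this section, we set up Givental's formalism for Chow groups.

\subsection{Correspondences}
Chow groups have complex coefficients and are graded by codimension. We write $N_1(X)$ for the lattice of $1$-cycles modulo numerical equivalence. The variables $z$ and $\la$ have degree $1$. \emph{Small} means topologically nilpotent.

A morphism $\h(X)\to\h(Y)$ is any element of $\CH(X\times Y)$, and we adjoin images of idempotents. A class on $X$ may always depend on an auxiliary smooth projective variety $B$, that is, lie in $\CH(X\times B)$. All constructions are natural in $B$. A formal function of $\tau\in\h(X)$ is a series $\sum F_m(\tau,\dots,\tau)/m!$, where $F_m$ is a symmetric correspondence from $X^m$. Such functions are multiplied, composed and differentiated by the usual formulas. The cycle class map turns them into power series on all of $H^*(X)$.

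A cycle over a ring of series is a series of the same shape whose coefficients are cycles. Identities between such cycles can be tested with linear functionals on the Chow group. They therefore descend along the inclusions of rings used below.

\subsection{Gromov--Witten classes}\label{ss:GW}
For a small series $t(z)\in\CH(X)\fm z$, put
\[
\Om^t_{g,n}=\sum_{\beta,m}\frac{Q^\beta}{m!}(\mathrm{st},\mathrm{ev}_1,\dots,\mathrm{ev}_n)_*\Big(\prod_{i=n+1}^{n+m}\mathrm{ev}_i^*t(-\psi_i)\cap[\Mb_{g,n+m}(X,\beta)]^{\rm vir}\Big).
\]
We view it as an $n$-linear form on $\h(X)$, and write $\Om_\tau$ when $t=\tau$ is independent of $z$. We assume $n\ge1$ throughout. The case $n=0$ of our theorems follows by inserting the unit, since pullback to $\Mb_{g,1}$ is injective.

We also use the equivariant theory for $T=\C^*$, and twisted theories. Given a bundle $\bigoplus N_\epsilon$ with nonzero weights $\epsilon$, the \emph{twisted theory} inserts $\prod_\epsilon c_{1/\epsilon\la}(R\pi_*\mathrm{ev}^*N_\epsilon)^{-1}$, where $c_s=\sum s^ic_i$. Its pairing is twisted by the same class of the bundle. This is the inverse equivariant Euler class with its leading power of $\la$ removed. We write $\Delta$ for the inverse of the pairing, $\rho^t$ for the adjoint, and $\rho^\dagger(z)=\rho(-z)^t$.

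Let $\cor{\cdots}$ denote genus-zero correlators with extra insertions $t(-\psi)$. Define $M$ by $(Ma,b)=(a,b)+\cor{a,\frac b{z-\psi}}$. The \emph{Givental cone} consists of the points $z+t+\cor{\frac{\cdot}{z-\psi}}$. Write $[\ ]_+$ for the part with nonnegative powers of $z$, and put
\[
b_k(w)=\frac{\prod_{j\le0}(w+jz)}{\prod_{j\le-k}(w+jz)},\qquad\text{so that}\quad b_{k+l}(w)=b_k(w)\,b_l(w-kz).
\]
We use the following standard facts. Their published proofs use only the splitting and pullback properties of virtual classes, linear equivalences on $\Mb_{0,n}$, and Grothendieck--Riemann--Roch for the universal curve. All of these are identities in Chow groups.

\begin{enumerate}
\item[(F1)] \cite{Gi} Each point of the cone is uniquely $zM(\tau)v$, with $\tau$ and $v(z)-1$ small. At this point $M=M(\tau)$, and the tangent space is $M(\tau)\CH(X)[z]$. It is preserved by $z\partial+\xi$ whenever $\partial$ is a derivation with $\partial Q^\beta=(\xi\cdot\beta)Q^\beta$. Moreover
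\[
\cor{\tfrac{\cdot}{z-\psi},\tfrac{\cdot}{w-\psi}}=\frac{(M(z)\otimes M(w))\Delta-\Delta}{z+w}.
\]
\item[(F2)] For a small scalar $s$ and a small divisor class $D$, we have $M(\tau+s+D;Q)=e^{(s+D)/z}M(\tau;Qe^D)$ and $\Om_{\tau+s+D}(Q)=\Om_\tau(Qe^D)$.
\item[(F3)] \cite{KM} At each of the first $n$ markings, the descendant insertion $x(-\psi)$ equals the insertion $[M^{-1}x]_+(-\bar\psi)$, where $\bar\psi$ is pulled back from $\Mb_{g,n}$.
\item[(F4)] \cite{CG,CCIT} Let $L$ be a line bundle, and let $d$ be a grading of the monomials $m$ of the coefficient ring with $d(Q^\beta)=L\cdot\beta$. If $\sum f_mm$ lies on the cone, then $\sum f_mb_{-d(m)}(c_1(L)\pm\la)m$ lies on the cone twisted by the inverse Euler class of $L$ with weight $\pm1$. The same holds for sums of line bundles.
\end{enumerate}

\subsection{The Givental action and summands}
An isomorphism $\rho(z)$ is \emph{symplectic} if $\rho^{-1}=\rho^\dagger$. Given classes $\Om$ on its target, $\rho^*\Om$ is the usual sum over stable graphs. It has $\Om$ at the vertices, $\rho(-\psi)$ at the legs, and
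\[
\frac{\Delta-(\rho(-\psi)\otimes\rho(-\psi'))\Delta}{\psi+\psi'}
\]
at the edges. The translation by $w(z)$ is
\[
(\Tr_w\Om)_{g,n}=\sum_m\frac1{m!}\pi_{m*}\Om_{g,n+m}\big(\,\cdot\,,(-\psi w(-\psi))^{\otimes m}\big),
\]
where $\pi_m$ forgets $m$ points. Put $\Om^{[v]}=\Tr_{v-1}\Om$. By dimension, this converges for each curve class if, modulo small terms, $v-1$ lies in the ideal generated by $z$ and $\CH^{\ge1}$. For an invertible scalar $\kappa$, put $\Om^{[\kappa v]}_{g,n}=\kappa^{2-2g-n}\Om^{[v]}_{g,n}$, in agreement with the dilaton equation. The graph manipulations of \cite[Section 2]{PPZ} give
\begin{equation}\label{e:rules}
(\rho_2\rho_1)^*=\rho_1^*\rho_2^*,\qquad\Tr_w\Tr_{w'}=\Tr_{w+w'},\qquad\Tr_w\rho^*=\rho^*\Tr_{\rho w}.
\end{equation}

\begin{lemma}\label{l:tv}
If $z+t=[zM(\tau)v]_+$, then $\Om^t=\Om_\tau^{[v]}$.
\end{lemma}
\begin{proof}
Replace $v$ by $1+sw$, where $w=v-1$. By (F1), $M$ is independent of $s$, and $[M^{-1}\partial_st]_+=zw$. By (F3) and \eqref{e:rules}, both sides solve the equation $\partial_s\Om_{g,n}=\pi_{1*}\Om_{g,n+1}(\cdot,-\psi w(-\psi))$. They agree at $s=0$.
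\end{proof}

Suppose $\rho\colon\h(X)\to\h(Y)\fm z$ satisfies $\rho\rho^\dagger=\id$. Put $\Pi=\id-\rho^\dagger\rho$ and $\Pi_0=\Pi|_{z=0}$. Then $\rho'=(\Pi_0\Pi\Pi_0)^{-1/2}\Pi_0\Pi$, with values in the image of $\Pi_0$, completes $\rho$ to a symplectic isomorphism.

We say that $\rho$ exhibits $\Om^Y$ as a \emph{summand} of $\Om^X$ if $\Om^X=(\rho,\rho')^*(\Om^Y\oplus\Om')$ for some $\Om'$. By \eqref{e:rules}, this does not depend on the completion $\rho'$. For each $(g,n)$, it is an identity involving finitely many coefficients of $\rho$ and finitely many classes. The rules \eqref{e:rules} also give the following. If $\rho_1$ and $\Psi\rho_1$ both exhibit summands, then $\Psi$ exhibits the second as a summand of the first. If each component of a symplectic isomorphism exhibits a summand, then $\Om^X$ is the pullback of their direct sum.

\section{Charts}\label{s:charts}
In this section, we study summands that are compatible with the quantum connection. All varieties map to a projective variety $X_0$, possibly a point, and $\omega$ is the pullback of an ample class on $X_0$. An effective class is \emph{contracted} if its $\omega$-degree is zero.

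Let $A$ be a $\C$-algebra with a given set of derivations. A \emph{based theory} over $A$ is one of the theories of Section~\ref{ss:GW} together with the following data:
\begin{itemize}
\item a specialization $Q^\beta\mapsto\chi(\beta)p^{\omega\cdot\beta}$, with $\chi(\beta)\in A$ and $p$ a formal variable;
\item a base point $\theta^0$ and a vector $v(z)$ over $A$;
\item for each given derivation $\partial$, a class $\xi_\partial\in\CH^{\le1}\otimes A$ with $\partial\chi(\beta)=(\xi_\partial\cdot\beta)\chi(\beta)$.
\end{itemize}
We require the quantum product at $\theta^0+\theta$ and the classes $\Om_{\theta^0+\theta}^{[v]}$ to be defined over $A\fm{p,\theta}$. We add to the derivations $p\partial_p$, with $\xi=\omega$, and the $\theta$-derivatives, with $\xi=0$. A superscript $0$ denotes the value at $p=\theta=0$.

\begin{definition}
A \emph{chart} from a based theory on $X$ to a based theory on $Y$ is a pair $(\tau,\rho)$ over $A\fm{p,\theta}$. Here $\tau$ is a class on $Y$ with $\tau^0$ the base point, and $\rho\colon\h(X)\to\h(Y)\fm z$ satisfies $\rho\rho^\dagger=\id$ and $\rho^0v_X=v_Y$. We require:
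\begin{enumerate}
\item $\rho$ exhibits $(\Om^Y_\tau)^{[\rho v_X]}$ as a summand of $(\Om^X_{\theta^0+\theta})^{[v_X]}$;
\item for each of the derivations,
\begin{equation}\label{e:flat}
z\partial\rho+\big((\xi^Y_\partial+\partial\tau)\star\big)\rho=\rho\,\big((\xi^X_\partial+\partial(\theta^0+\theta))\star\big).
\end{equation}
\end{enumerate}
\end{definition}

A ring homomorphism that respects the derivations and the sums defining the two based theories takes charts to charts. At $z=0$, equation \eqref{e:flat} gives
\begin{equation}\label{e:hom}
\rho(\gamma\star\gamma')=\partial_\gamma\tau\star\rho(\gamma').
\end{equation}
Thus, at $z=0$, the class $\rho(1)$ is invertible with inverse $\rho(\rho^t1\star\rho^t1)$, and $d\tau=\rho(1)^{-1}\star\rho$ is split surjective.

The next lemma is a version of the reconstruction from initial conditions in \cite{HYZZ,I2}.

\begin{lemma}\label{l:rigid}
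If the two based theories and $\rho^0$ are defined over a subring $A'\subset A$, then so is the chart. If they are homogeneous, then so is the chart.
\end{lemma}
\begin{proof}
Take the part of order $k\ge1$ in $(p,\theta)$ of \eqref{e:flat}, for $\partial=p\partial_p+\theta\partial_\theta$. At $p=0$ we have $\omega\star=\omega\cup$ by the divisor equation. This operator is nilpotent, and it commutes with $\rho^0$ and with quantum multiplication. Hence
\[
\rho_k+z^{-1}(\tau_k\star)\rho^0=(kz+\operatorname{ad}\omega)^{-1}G_k,
\]
where $G_k$ is built from terms of lower order and the two quantum products. Apply this to $1$ and take the residue at $z=0$. This determines $\tau_k$ over $A'$, and then $\rho_k$. The defining identities descend to $A'$.
\end{proof}

\begin{lemma}\label{l:desc}
Let $(\tau_i,\rho_i)$ be charts from $W$ to $Y_i$, for $i=1,2$.
\begin{enumerate}
\item Fix $\partial$ and let $L_i=(\xi^{Y_i}_\partial+\partial\tau_i^0)\star$ at $p=\theta=0$. If $C\mapsto L_2C-CL_1$ is injective, then $\rho_2\rho_1^\dagger=0$.
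\item If $\rho_2=\Psi\rho_1$, then $\Psi$ induces a chart from $Y_1$ to $Y_2$ with initial value $\Psi^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{e:flat} and its adjoint, $\rho_2\rho_1^\dagger$ intertwines the connections of $Y_1$ and $Y_2$. Its lowest coefficient in $(p,\theta,z)$ therefore satisfies $L_2C=CL_1$. This proves (1).

For (2), we have $\Psi=\rho_2\rho_1^\dagger$, and $\Psi$ exhibits $(\Om^{Y_2}_{\tau_2})^{[\Psi\rho_1v]}$ as a summand of $(\Om^{Y_1}_{\tau_1})^{[\rho_1v]}$. A small translation replaces $\rho_1v$ by $\rho_1^0v$. Since $d\tau_1$ is split surjective, we can substitute $\theta=\theta(\theta')$ so that $\tau_1=\tau_1^0+\theta'$.
\end{proof}

\section{Localization and shift operators}\label{s:loc}
In this section, $W$ is a connected smooth projective $T$-variety with fixed locus $Z$. We attach a chart to each fixed component $F$.

Let $w_i=\epsilon_i\la+\delta_i$ be the equivariant Chern roots of the normal bundle of $F$, and put $e_F=\prod_i\epsilon_i\la$. We give $F$ the theory twisted by this bundle, with $\chi(\beta)=Q^\beta\prod_i(\epsilon_i\la)^{-\delta_i\cdot\beta}$. Recall that $\CH_T(W)$ is free over $\C[\la]$, that it injects into $\CH_T(Z)$, and that the Gysin sequences of the Bia{\l}ynicki-Birula cells are short exact \cite{Br}.

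\begin{proposition}\label{p:loc}
For small $\theta$ and $v-1$, there are a small class $\tau$ on $Z$ and a symplectic isomorphism $\rho\colon\h(W)\to\h(Z)\fm z$, over $\C[\la^{\pm1/2}]\fm Q$, such that
\begin{equation}\label{e:loc}
e_F^{-1/2}M_W(\theta)|_F=M_F(\tau_F)\rho_F,\qquad(\Om^W_\theta)^{[v]}=\rho^*\big((\Om^Z_\tau)^{[\rho v]}\big).
\end{equation}
Here $M_W|_F$ is expanded at $z=0$.
\end{proposition}

Differentiating the first identity shows that $(\tau_F,\rho_F)$ is a chart, with $\xi^F=\xi|_F$ for the derivation $\xi Q\partial_Q$. It also shows that points of the cone of $W$ restrict to points of the twisted cone of $F$. The proof follows the organization of \cite[Section 3]{CGT}.

\begin{proof}
By \eqref{e:rules} we may take $v=1$. We use the full inverse Euler twist. Removing its leading power of $\la$ produces $\chi$ and the factors $e_F^{-1/2}$.

Apply virtual localization \cite{GP}. A \emph{vertex} of a fixed stable map is a one-dimensional connected component of the preimage of $Z$. The other irreducible components of the curve cover orbit closures. A node between a vertex and an orbit cover has nonzero smoothing weight, so it persists in fixed deformations. By the splitting axiom, the localization contribution factors at this node, with the factor $1/(-\psi-\psi')$.

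Define $t(z)$, $l(z)$ and $e(z,w)$ as the contributions to
\[
\theta+\cor{\tfrac\cdot{z-\psi}}^W,\qquad M_W(\theta),\qquad\cor{\tfrac\cdot{z-\psi},\tfrac\cdot{w-\psi}}^W,
\]
restricted to $Z$, of the fixed loci on which the descendant markings lie on orbit covers. We include the terms $\theta|_Z$ and $\id|_Z$. These series are regular at $z=w=0$. Let $M=M_Z(\tau)$ be the fundamental solution of $Z$ with background $t$.

Remove from a fixed stable map the vertices that survive in $\Mb_{g,n}$. What remains consists of rational trees of three kinds: tails, trees carrying one of the $n$ markings, and trees joining two surviving vertices. Their sums are $t$, $l$ and $e$. Thus $\Om^W_\theta$ is a sum over stable graphs of descendant classes of $Z$ with background $t$, legs $l(-\psi)$ and edges $e(-\psi,-\psi')$. By (F3), it is the graph sum of $\Om^{Z,t}$ with legs and edges given by
\[
\rho=[M^{-1}l]_+,\qquad\bar e=[(M(z)^{-1}\otimes M(w)^{-1})e]_{+}.
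\]

For a power series $x$, put $Px=x+\cor{x(-\psi),\frac\cdot{z-\psi}}^Z$. By (F1), $Px=M[M^{-1}x]_+$. Sorting genus-zero fixed loci by the positions of the descendant markings gives
\[
M_W|_Z=Pl=M\rho,\qquad
\cor{\tfrac\cdot{z-\psi},\tfrac\cdot{w-\psi}}^W\big|_Z=\cor{\tfrac\cdot{z-\psi},\tfrac\cdot{w-\psi}}^Z+(P\otimes P)e.
\]
The first identity shows that $\rho$ is symplectic. The second, with (F1), gives $(z+w)\bar e=(\rho(z)\otimes\rho(w))\Delta-\Delta$. Hence $\Om^W_\theta=\rho^*\Om^{Z,t}$. Finally $z+t=[zM_W1|_Z]_+=[zM\rho1]_+$, and Lemma~\ref{l:tv} applies.
\end{proof}

Localization also shows that the coefficients of $M_W|_F$ are rational in $z$, with poles only at $z=0$ and at $\epsilon_i\la+kz=0$ for $k>0$.

Let $F_0$ be the source of $W$, that is, the component with positive normal weights. Define $\gamma_F\in N_1(W)$ by requiring $\xi\cdot\gamma_F$ to be the weight of $\xi$ on $F_0$ minus its weight on $F$, for every equivariant line bundle $\xi$. The class $\gamma_F$ is effective, and it is nonzero for $F\ne F_0$. The \emph{shift operator} is
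\begin{equation}\label{e:shift}
(\cS f)|_F=Q^{\gamma_F}\prod_ib_{\epsilon_i}(w_i)\,e^{-z\partial_\la}(f|_F).
\end{equation}

\begin{proposition}[{\cite[Theorem 3.14]{I1}}]\label{p:shift}
The operator $M_W(\theta)^{-1}\cS M_W(\theta)$ preserves $\CH_T(W)[z]\fm Q$. In particular, $\cS$ preserves each tangent space of the cone.
\end{proposition}

The proof in \cite{I1} uses virtual localization to identify this operator with the two-point correspondence of sections of the Seidel fibration over $\PP^1$. It is therefore valid in Chow groups.

\section{A Lefschetz lemma}\label{s:lef}
In this section, we compare the cones of a smooth projective variety $X$ and of a smooth divisor $i\colon D\to X$. No positivity is assumed. The auxiliary space below was used by Fan--Lee \cite{FL}, and the semi-positive case is close to \cite{Wa}.

Let the coefficient ring be a completed monoid ring, with monomials well-ordered compatibly with multiplication. Let $d$ be a grading of the monomials with $d(Q^\beta)=D\cdot\beta$. Series $f=z+\sum f_mm$ on $X$ and $g=z+\sum g_mm$ on $D$ are \emph{matched} if, with $d=d(m)$,
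\begin{equation}\label{e:match}
g_m=i^*f_m\prod_{j=1}^d(D+jz)\quad(d\ge0),\qquad
f_m=i_*\Big(g_m\prod_{d<j<0}(D+jz)\Big)\quad(d<0).
\end{equation}
On the cone, the negative part of the coefficient of $m$ is determined by the earlier coefficients. We call this condition the \emph{cone equation at $m$}.

\begin{lemma}\label{l:lef}
Let $f,g$ be matched and satisfy the cone equations before $m$. If $d(m)\ge0$ and $f$ satisfies the cone equation at $m$, then so does $g$. If $d(m)<0$ and $g$ satisfies it, then so does $f$. The same holds $T$-equivariantly.
\end{lemma}
\begin{proof}
The equivariant case follows by applying the lemma to fibre classes in finite approximations of the Borel construction. We discard the monomials after $m$.

\emph{The auxiliary space.} Let $X'$ be the blowup of $X\times\PP^1$ along $D\times0$, with the $\C^*$-action on $\PP^1$ and parameter $\mu$. Let $G$ be the exceptional divisor, and let $X_s$ and $D'$ be the strict transforms of $X\times0$ and $D\times\PP^1$. The fixed loci are $X_s$, $D=G\cap D'$ and $X_\infty=X\times\infty$. With $w=\mu-D$, the classes $(X_s,G,D')$ restrict to them as
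\[
(w,D,0),\qquad(0,\mu,-w),\qquad(0,0,D).
\]
A curve class $\beta'$ over $\beta$ gets the weight $Q^\beta x^{D'\cdot\beta'}$ if $X_\infty\cdot\beta'=0$, and the weight zero otherwise. We use Laurent series in $x$, and order the monomials $m'x^n$ lexicographically. For $k\in\Z$, put
\[
I_k=\sum_{m',n}m'x^n\,F_{m'}\,b_{d-n+k}(X_s)\,b_{n-d}(G)\,b_{-n}(D'),\qquad d=d(m').
\]
For $d\ge0$, the class $F_{m'}$ is the pullback of $f_{m'}\prod_{j=1}^d(D+jz)$. For $d<0$, the product contains a factor $G$ or $D'$. We then read $F_{m'}$ times that factor as the pushforward of $g_{m'}$ from that divisor. The sum is bounded below in $n$ because $X_s\cap D'=\emptyset$.

Call a series \emph{regular} if its expansion at $z=\infty$ has non-localized coefficients. Each $I_k$ is regular. Formula \eqref{e:shift} gives $\cS^kI_0=I_k$ for $k\ge0$, and on $X'\setminus X_\infty$ also for $k<0$. By \eqref{e:match}, the restrictions of $I_0$ to the three fixed loci are the modifications (F4) of
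\begin{equation}\label{e:three}
\sum m'(1+x)^{D/z+d}f_{m'},\qquad e^{x/z}\sum m'x^dg_{m'},\qquad\sum m'x^df_{m'}.
\end{equation}
The gradings used are $n-d$ for the first series, $n$ and $d-n$ for the second, and $0$ for the third. By (F2) and (F4), the restrictions satisfy the twisted cone equations wherever $f$ and $g$ satisfy theirs. Let $\eta\in z^{-1}\CH[z^{-1}]$ be the failure of the cone equation in question, and now put $d=d(m)$. In \eqref{e:three}, $\eta$ first appears at $mx^d$. It appears there on $D$ if $d\ge0$, and on $X_\infty$ if $d<0$.

\emph{Comparison with the cone.} Let $I'$ be the point of the cone of $X'$ with the same polynomial part as $I_0$ at $z=\infty$. By Proposition~\ref{p:shift}, $\cS^kI'$ is regular for $k\ge0$. It is regular on $X'\setminus X_\infty$ for $k<0$. To see this, apply the proposition to the inverse action, and divide by a power of the orbit variable before specializing the Novikov variables.

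Let $\delta$ be the first nonzero coefficient of $I_0-I'$, if there is one. Besides $z=0$, it can have poles only at $\mu=-kz$ on $X_s$ and at $\mu=kz$ on $D$, for $k>0$. The first coefficient of $\cS^k(I_0-I')$ vanishes on $D$ and $X_\infty$. So its restriction $b_k(w)\delta(\mu-kz)$ to $X_s$ is $w$ times a regular series. This excludes the pole at $\mu=-kz$. Likewise, the first coefficient of $\cS^{-k}(I_0-I')$ vanishes on $X_s$. So its restriction $b_{-k}(\mu)b_k(-w)\delta(\mu+kz)$ to $D$ is $w$ times a regular series, which excludes the pole at $\mu=kz$.

Hence $\delta$ is a polynomial in $z^{-1}$, without constant term and with non-localized coefficients. On each fixed locus it equals the failure of the twisted cone equation for $I_0$. Thus $I_0=I'$ before $mx^d$. If $\eta\ne0$, then $\delta$ is the coefficient of $mx^d$.

If $d\ge0$, then $\delta|_{X_s}=0$, so $w$ divides $\delta|_D$. But $\delta|_D$ is the principal part of $\eta\,b_{-d}(-w)$ at $z=0$, whose leading term in $\mu$ is $\eta(-\mu)^{-d}$. This is impossible. If $d<0$, then $\delta$ vanishes on $X_s$ and $D$, so $\mu$ divides $\delta|_{X_\infty}=\eta$. This is also impossible. Therefore $\eta=0$.
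\end{proof}

\section{Master spaces}\label{s:master}
In this section, we construct the variety $W$ and a special point of its cone.

\subsection{Geometry}
\begin{definition}
A \emph{master space} for $f\colon X_-\dashrightarrow X_+$ is a smooth projective $T$-variety $W$, with an invariant morphism to $X_0$ and an invariant simple normal crossing divisor $E=\bigcup E_j$, satisfying the following.
\begin{enumerate}
\item[(M1)] The source and the sink are $X_-$ and $X_+$. They are divisors with normal weights $1$ and $-1$, and the orbits induce $f$.
\item[(M2)] $E$ is disjoint from $X_\pm$. The prime divisors outside the open cell of $X_-$ are $X_+$ and the $E_j$.
\item[(M3)] $K_W+(1+c)X_-+(1-c)X_+-\sum a_jE_j$ is pulled back from $X_0$, for some $c\ge1$ and $a_j\ge0$. Either $c=1$, or the normal bundle of $X_+$ is ample over $X_0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:W}
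An $H$-negative map has a master space over a point, with $c=1$. It carries an ample class $\Theta$ that restricts to a multiple of $H$ on $X_-$.
\end{proposition}
\begin{proof}
Write $K=K_{X_-}$. After replacing $H$ by a multiple, $H$ and $H+K$ are very ample, and there is an integer $m$ with the following property. For $k=m-1$ and $k=m$, the divisor $f_*(H+kK)$ is very ample and has the same sections as $H+kK$.

Let $L_-$ and $L_+$ be the total spaces of $K_{X_-}^{-1}$ and $K_{X_+}$, with weights $1$ and $-1$. Where $f$ is an isomorphism, we identify the complements of their zero sections by inversion. The space $\bigoplus_{k=0}^mH^0(X_-,H+kK)$ is a linear system on $L_-$, with the $k$-th summand of fibre degree $k$. It is also a linear system on $L_+$, with the $k$-th summand of fibre degree $m-k$, because $f^{-1}$ contracts no divisor. The first two summands embed $L_-$, and the last two embed $L_+$. So the closure of the common image contains $L_-$ and $L_+$ as open sets.

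Let $W$ be an equivariant projective log resolution that is an isomorphism over $L_-\cup L_+$, and let $E$ be the complement of this open set. Then (M1) and (M2) hold. For $\Theta$, take a large multiple of the hyperplane class minus a suitable divisor supported on $E$.

The differential of the tautological form on $L_+$ is a nowhere vanishing volume form. On $L_-$ it has a double pole along $X_-$ and no zeros. Hence $K_W=-2X_-+\sum a_jE_j$. The valuation of $E_j$ has no centre on $L_-$. So its centre on the projective completion of $L_-$ lies in the total space of $K_{X_-}$. This variety is smooth and the form is regular on it. Therefore $a_j\ge0$.
\end{proof}

Fix a master space for an $H$-negative map. Let $\ell$ be the class of a general orbit closure, and put
\[
y=Q^\ell,\qquad d_\pm=d_\pm(\beta)=X_\pm\cdot\beta,\qquad w_\pm=[X_\pm]|_{X_\pm}=\nu_\pm\mp\la.
\]
For a divisor $D$ on $X_-$, let $\overline D$ be the closure of its pullback to the open cell. It restricts to $D$ on $X_-$ and to $f_*D$ on $X_+$, and $\overline D\cdot\ell=0$. By (M2), the $\overline D$, $X_+$ and the $E_j$ generate $\operatorname{Pic}W$. Hence
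\begin{equation}\label{e:N1}
N_1(X_-)=\{\beta\in N_1(W):d_+=0,\ E_j\cdot\beta=0\text{ for all }j\},
\end{equation}
where the inverse to the inclusion is given by the closure of the graph of the projection from the open cell. The map $N_1(X_+)\to N_1(X_-)$ dual to $f_*$ is $\beta\mapsto\beta-d_+\ell$.

\subsection{A special point of the cone}
In this subsection, we keep only the contracted classes. Let $\cS_-=\cS$, and let $\cS_+=y\cS^{-1}$ be the shift operator of the inverse action. Put
\[
\cD_\pm=z^{-1}\big(z[X_\pm]Q\partial_Q+[X_\pm]-\cS_\pm\big).
\]
By \eqref{e:shift}, $\cD_+$ and $\cD_-$ commute. By (F1) and Proposition~\ref{p:shift}, they send a point of the cone to a tangent vector at that point. We look for a common zero, following the idea of \cite{I1}.

Let $\cK\subset\CH_T(W)$ consist of the classes whose restrictions to $X_\pm$ are independent of $\la$. With $i_\pm$ the inclusions of $X_\pm$, we have
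\begin{equation}\label{e:K}
\CH_T(W)[z]=\cK[z]\oplus\bigoplus_{\pm}\bigoplus_{k\ge1}i_{\pm*}\big(b_{k-1}(w_\pm-z)\CH(X_\pm)[z]\big).
\end{equation}
The restrictions $\cK\to\CH(X_\pm)$ are surjective. Up to later monomials, $\cD_\pm$ acts on the coefficient of $Q^\beta$ by $d_\pm+\cN_\pm$, where $\cN_\pm=i_{\pm*}z^{-1}(1-e^{-z\partial_{w_\pm}})i_\pm^*$. The operator $\cN_\pm$ acts by $k$ on the summand $(\pm,k)$ of \eqref{e:K}, and by zero on the others.

Let $C_\pm$ be the monoid of contracted classes with $d_\mp=0$ and $E_j\cdot\beta\ge0$ for all $j$.

\begin{proposition}\label{p:point}
There are a small homogeneous class $\theta^0$ and a homogeneous linear map $\Up\colon\cK\to\CH_T(W)[z]\fm Q$, with $\Up\alpha=\alpha+O(Q)$, such that $I(\alpha)=M_W(\theta^0)\Up\alpha$ satisfies $\cD_\pm I(\alpha)=0$ and
\begin{equation}\label{e:bessel}
I(\alpha)|_{X_\pm}=\sum_{\beta\in C_\pm}\sum_{k\ge0}f^\pm_\beta(\alpha)\,\frac{Q^\beta y^k}{k!\,z^k}\,b_{-d_\pm-k}(w_\pm).
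\end{equation}
Here $f^\pm_\beta(\alpha)\in\CH(X_\pm)[z^{\pm1}]$ and $f_0^\pm(\alpha)=\alpha|_{X_\pm}$. Moreover $f^-_\beta(1)=O(z^{-2})$ if $\beta\ne0$ and $d_-\le0$.
\end{proposition}
\begin{proof}
\emph{Matched systems.} Let $D_j$ run over the components of $E+X_-+X_+$. Put $D_J=\bigcap_{j\in J}D_j$, with $D_\emptyset=W$, and $J(\beta)=\{j:D_j\cdot\beta<0\}$. A \emph{matched system} is a family of series $f^J$ on the $D_J$ such that each pair $(f^J,f^{J\cup j})$ satisfies \eqref{e:match}. By transversality, its coefficients of $Q^\beta$ are freely determined by the one on $D_{J(\beta)}$.

Every $J$ is reached from $J(\beta)$ by adding indices of nonnegative degree and removing indices of negative degree. So Lemma~\ref{l:lef} shows, by induction on $\beta$, that matched systems of cone points are freely parametrized by the polynomials $p_\beta=[f^{J(\beta)}_\beta]_+$.

Define $\cS_-$ on the strata not contained in $X_-$ by \eqref{e:shift}, with the normal bundles in $D_J$ and the prefactors $Q^{\gamma_F}$ of $W$. On a connected component of a proper stratum, this is its own shift operator times a nonzero effective monomial. So it preserves tangent spaces and has no constant term.

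These operators preserve \eqref{e:match}. Indeed, consider a fixed component $F$ of a stratum. If $F\not\subset D_j$, the prefactor has $D_j$-degree zero, and $\cS_-$ commutes with restriction to and pushforward from $F\cap D_j$. If $F\subset D_j$ with normal weight $\epsilon$, the relation reads $f_\beta|_F=b_{-d}(D_j)g_\beta|_F$. The prefactor lowers $d$ by $\epsilon$, and $b_\epsilon(D_j)b_{-d}(D_j-\epsilon z)=b_{\epsilon-d}(D_j)$. The same applies to $\cS_+$ on the strata not contained in $X_+$.

\emph{Choice of $p_\beta$.} Suppose that $\cD_\pm f$ vanish before $Q^\beta$. Their coefficients $R_\pm$ of $Q^\beta$ are then polynomials in $z$, being leading coefficients of tangent vectors. On $W$ and on the strata of $E$, commutativity gives
\[
(d_++\cN_+)R_-=(d_-+\cN_-)R_+,
\]
where $\cN_\pm=0$ on proper strata. On the strata $X_\pm$, vanishing follows from vanishing on $W$, since $b_k(w_\pm)$ is not a zero divisor.

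If $d_+>0$, then on $D_{J(\beta)}$ we have $R_+=(d_++\cN_+)p_\beta+(\text{known terms})$. Choose $p_\beta$ to make this zero. Then $R_+=0$ on all strata by matching, and $R_-=0$ by commutativity. The case $d_->0$ is symmetric.

If $d_+\le0$ and $d_-\le0$, take $p_\beta=0$. Consider $R_-$ on a fixed component other than $X_-$. It involves only $d_-f_\beta$ and a coefficient of $X_-$-degree $d_--1$. Both vanish there, since coefficients of negative $X_-$-degree are supported on $X_-$. On $X_-$, write $f^\emptyset_\beta=b_{-d_-}(w_-)g_\beta$, where $g$ is the series on the stratum $X_-$. The equation $R_-=0$ says that $g_\beta$ is independent of $\la$. This holds for the earlier coefficients, and hence for the negative part of $g_\beta$. The polynomial part of $g_\beta$ is zero by our choice. So $R_-=0$, and symmetrically $R_+=0$.

\emph{Conclusion.} Write $f^\emptyset=zM_W(\theta^0)\Up1$. Repeat the construction with an extra variable $\varepsilon$ satisfying $\varepsilon^2=0$, taking $p_\varepsilon=\alpha$. The coefficient of $\varepsilon$ is a tangent vector $I(\alpha)$ killed by $\cD_\pm$. By uniqueness at each step, everything is homogeneous and $I(1)=f^\emptyset/z$.

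On $X_+$, the equation $\cD_+I=0$ says that the coefficient of $Q^\beta$ is $g_\beta b_{-d_+}(w_+)$, with $g_\beta$ independent of $\la$. The equation $\cD_-I=0$ says that $zd_-g_\beta=g_{\beta-\ell}$. By matching, $g_\beta=0$ if $d_-<0$ or if some $E_j\cdot\beta<0$. This gives \eqref{e:bessel} on $X_+$, and the case of $X_-$ is the same. The last assertion restates the choice $p_\beta=0$.
\end{proof}

From now on, $W$ has the base point $\theta^0$ and the vector $v=\Up1$. Put $\mathbb S_\pm=M_W^{-1}\cS_\pm M_W$. By \eqref{e:K} and induction on $\beta$,
\begin{equation}\label{e:span}
\text{the vectors }\Up\alpha,\ \mathbb S_\pm\Up\alpha\ (\alpha\in\cK)\text{ span }\CH_T(W)[z]\fm Q\text{ topologically over }\C[\la,z]\fm Q.
\end{equation}
Apply this to the graph of $Z\to W$, with $B=Z$. It shows that, once $\la$ is inverted, a correspondence from $W$ is determined by its values on these vectors.

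\section{Splitting off $X_+$}\label{s:A}
In this section, we conjugate the chart of $X_+$ and prove Theorem~\ref{t:A}.

\subsection{Stationary phase}
Let $\varphi(\xi)$ have a nondegenerate critical point at $\xi=0$. We write $\langle g\rangle_\varphi$ for the formal stationary phase expansion of $\int e^{(\varphi-\varphi(0))/z}g\,d\xi$, normalized so that $\langle1\rangle_\varphi=(\det\varphi''(0))^{-1/2}(1+O(z))$. It is given by Wick's formula, so it commutes with ring homomorphisms. It also satisfies integration by parts. A small perturbation of the phase may be treated either by expanding its exponential or by moving the critical point.

Let $F$ be a fixed component with Chern roots $w_i=\epsilon_i\la+\delta_i$. We pass to a flag bundle when the roots are needed. For Laurent polynomials in variables $t_i$, define a linear map by $\Av(\prod t_i^{k_i})=\prod b_{k_i}(w_i)$. Let $s(t)$ be a Laurent polynomial with small coefficients. Let $\sigma$ be the critical point near $(\epsilon_i\la)$ of
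\[
\varphi=\sum_i(t_i-\epsilon_i\la\log t_i)+s(t),
\]
and use the coordinates $t_i=\sigma_ie^{\xi_i}$.

\begin{lemma}\label{l:gauss}
Suppose that $M_W(\theta^0)x|_F=\Av(e^{s/z}g_x)$ for certain vectors $x$. After using \textup{(F2)}, the chart of $F$ has $\chi(\beta)=Q^\beta\prod\sigma_i^{-\delta_i\cdot\beta}$ and $\xi^F_\partial=\xi|_F+\partial\varphi(\sigma)-\sum\delta_i\partial\log\sigma_i$, and
\begin{equation}\label{e:gauss}
M_F(\tau^0)\rho^0x=\Gamma^{-1}\big\langle e^{-\sum\delta_i\xi_i/z}g_x(\sigma e^\xi)\big\rangle_\varphi.
\end{equation}
Here $\Gamma=1+O(\la^{-1})$ lies in $\CH(F)[\la^{-1}]\lau z$ and is independent of $Q$.
\end{lemma}
\begin{proof}
First let $s=0$. Integration by parts shows that the integrals of the monomials $t^k$ against $\prod e^{t_i/z}t_i^{-w_i/z}dt_i/t_i$ satisfy the recursion $b_{k+1}(w)=(w-kz)b_k(w)$. So $\Av$ is this integral divided by the integral of $1$. Define $\Gamma=e_F^{1/2}\langle e^{-\sum\delta_i\xi_i/z}\rangle$ for this phase.

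Now insert $e^{s/z}g_x$ and move the critical point. We obtain the right-hand side of \eqref{e:gauss}, multiplied by the exponential of
\[
z^{-1}\Big(\varphi(\sigma)-\varphi(\sigma)|_{s=0}-\sum\delta_i\log(\sigma_i/\epsilon_i\la)\Big).
\]
By (F2), this factor can be removed from \eqref{e:loc}, with the stated changes to $\chi$ and $\xi^F_\partial$.
\end{proof}

We may treat $\sum\delta_i\xi_i$ as a nilpotent perturbation of the phase. For an amplitude $g$ regular in $z$, this gives
\begin{equation}\label{e:nilp}
\langle e^{-\sum\delta_i\xi_i/z}g\rangle_\varphi=e^{n/z}(\det\varphi'')^{-1/2}\big(g(0)+O(z,\delta)\big),
\end{equation}
where $n\in\CH^{\ge2}$ does not depend on $g$.

\subsection{The conjugate chart}
\begin{proposition}\label{p:main}
Let $W$ be a master space with an ample class $\Theta$, and put $\Lambda=\Lambda_{\Theta|_{X_-}}$. Over $\Lambda$, with the derivations $DQ\partial_Q$, there is a homogeneous chart $(\tau_+,\Psi_+)$ between the untwisted theories of $X_-$ and $X_+$. The source has base point $0$, vector $1$ and $\xi=D$. The target has $\chi(\beta)=Q^{\beta-d_+\ell}$ and $\xi=f_*D$. Moreover $\Psi_+^0v^-(\alpha)=v^+(\alpha)$, where the series $v^\pm(\alpha)$, regular in $z$, are given by factorizations
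\begin{equation}\label{e:vpm}
M_{X_\pm}(\bar\tau_\pm)\,v^\pm(\alpha)=\sum_{\beta\in C_\pm,\ E_j\cdot\beta=0}f^\pm_\beta(\alpha)\,Q^{\beta-d_+\ell}.
\end{equation}
Here $\bar\tau_-$ is a multiple of the unit, and $\tau_+^0=\bar\tau_+-\bar\tau_-$.
\end{proposition}

\begin{proof}
Let $A$ be the ring of finite sums of homogeneous series $\sum a_\beta Q^\beta$, with $\beta\in N_1(W)$, $a_\beta\in\C[\la^{\pm1/2}]$ and $\Theta\cdot\beta\to\infty$. Write $\ord$ for the least $\Theta$-degree. The charts of Proposition~\ref{p:loc} are defined over $A$. Call those of $X_\pm$ $\rho_\pm$.

\emph{Step 1: the chart of $X_+$ is algebraic in $y$.} By \eqref{e:bessel}, Lemma~\ref{l:gauss} applies to $X_+$ with
\[
s=y/t,\qquad g_{\Up\alpha}=\sum_{\beta\in C_+}f_\beta^+(\alpha)Q^\beta t^{-d_+}.
\]
For $\mathbb S_+\Up\alpha$ and $\mathbb S_-\Up\alpha$, the amplitude is multiplied by $t$ and $y/t$ respectively. The critical point is the root $\sigma=-\la+O(y)$ of $\sigma^2+\la\sigma=y$, and
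\[
\varphi-\varphi(\sigma)=\sigma(e^\xi-1-\xi)+(\la+\sigma)(e^{-\xi}-1+\xi).
\]
Put $\kappa=(\la+2\sigma)^{-1/2}$ and $P^\beta=Q^\beta\sigma^{-d_+}$. Let $R$ be the ring of finite sums of homogeneous series $\sum a_\beta P^\beta$ with
\[
a_\beta\in\C[\la^{-1},\sigma/\la,(\la^{1/2}\kappa)^{\pm1}].
\]
Here $\beta$ runs over effective classes of bounded $\omega$-degree with $d_-=0$ and all $E_j\cdot\beta\ge0$.

After multiplication by $\la^{1/2}$, the right-hand side of \eqref{e:gauss} for $x=\Up\alpha$ has coefficients in $R$. Take $\alpha=1$ and solve \eqref{e:gauss} for $\tau^0$ and $\la^{1/2}\rho_+^0\Up1$ by induction on the monomials $P^\beta$. The first step is \eqref{e:nilp}. At each later step, the new terms are read off from the coefficients of $z^k$ with $k\ge-1$. Hence $\tau^0$ and all the $\la^{1/2}\rho_+^0\Up\alpha$ and $\la^{-1/2}\rho_+^0\mathbb S_\pm\Up\alpha$ have coefficients in $R$. So does the based theory of $X_+$, up to powers of $\la^{1/2}$.

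The coefficients $a_\beta$ have degree at most $0$. By (M3),
\[
\deg P^\beta=-cd_+-\sum a_jE_j\cdot\beta+O(1).
\]
Therefore, on the support of an element of $R$,
\begin{equation}\label{e:bound}
d_+\text{ is bounded above, and }K_W\cdot\beta\text{ is bounded below.}
\end{equation}
The second bound uses the last sentence of (M3). This is where we need the conditions $E_j\cdot\beta\ge0$.

\emph{Step 2: conjugation.} We have $\kappa^{-4}=\la^2+4y$. So the field $\mathbb K=\C(\la^{1/2},y,\kappa)$ has an automorphism $x\mapsto\bar x$ over $\C(\la^{1/2},y)$ with
\[
\bar\kappa=\la^{-1/2}(1+4y/\la^2)^{-1/4},\qquad\bar\sigma=-\la-\sigma=y/\la+\cdots.
\]
Choose $r>0$ with $(\Theta+rK_W)\cdot\ell=0$. Let $\cR\subset A$ consist of the finite sums of homogeneous series $\sum_ix_iQ^{\beta_i}$, with $x_i\in\mathbb K$, such that
\[
(\Theta+rK_W)\cdot\beta_i,\qquad\ord(x_iQ^{\beta_i}),\qquad\ord(\bar x_iQ^{\beta_i})
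\]
all tend to infinity. By the first condition, each coset of $\Z\ell$ receives finitely many terms. Thus conjugation is a well-defined automorphism of the ring $\cR$. It commutes with the derivations $\xi Q\partial_Q$.

A homogeneous series in $A$ with polynomial coefficients in $\la$ has $K_W\cdot\beta$ bounded below on its support. So it lies in $\cR$ and is fixed by conjugation. This applies to the based theory of $W$, and to the coefficients in \eqref{e:span}.

The conjugate of $P^\beta$ is
\begin{equation}\label{e:Pbar}
Q^{\beta-d_+\ell}(\la+\bar\sigma)^{d_+},
\end{equation}
which has order $\Theta\cdot\beta-d_+\Theta\cdot\ell$. Hence $R\subset\cR$ by \eqref{e:bound}. For a fixed power of $z$, the bounds \eqref{e:bound} for $\rho_+^0\Up\alpha$ and $\rho_+^0\mathbb S_\pm\Up\alpha$ are uniform in $\alpha$, because $\deg\alpha\ge0$. So \eqref{e:span} shows that $\rho_+^0$ is defined over $\cR$. By Lemma~\ref{l:rigid}, so is the whole chart. Its conjugate $\bar\rho_+$ is a second chart from the same based theory of $W$ to $X_+$.

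\emph{Step 3: the conjugate chart factors through $X_-$.} Apply Lemma~\ref{l:desc}(1) with $\partial=[X_-]Q\partial_Q$. For the chart of a fixed component $F\ne X_-$ given by Proposition~\ref{p:loc}, the operator $L_1$ is small, since $[X_-]|_F=0$. For $\bar\rho_+$, we have $\partial\varphi(\sigma)=y/\sigma=\la+\sigma$. So $L_2=\la+\bar\sigma+\bar N$, where $N$ is a homogeneous operator of degree $1$ over $R$.

The monomials $P^\beta$ in $(N/\la)^k$ have degree at least $k-O(1)$. Hence the order of $(\bar N/\la)^k$ tends to infinity. It follows that $C\mapsto L_2C-CL_1$ is $\la$ times the sum of the identity and a topologically nilpotent operator. So it is invertible, and $\bar\rho_+\rho_F^\dagger=0$. Since $\sum_F\rho_F^\dagger\rho_F=\id$, we get $\bar\rho_+=\Psi\rho_-$. Lemma~\ref{l:desc}(2) gives a chart $\Psi$ between the twisted theories of $X_-$ and $X_+$. We multiply both of its vectors by $\la^{1/2}$.

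\emph{Step 4: the limit $\la\to\infty$.} Let $\cO\subset A$ be the subring of series in the monomials $Q^\beta\la^{-d_--j}$ with $j\ge0$, $d_+\ge0$ and all $E_i\cdot\beta\ge0$. Send such a monomial to zero if one of these inequalities is strict, and to $Q^\beta$ otherwise. By \eqref{e:N1}, this is a homomorphism $\cO\to\Lambda$.

By \eqref{e:Pbar}, the conjugate of $R$ lies in $\cO$. The conjugate of $P^\beta$ reduces to $Q^{\beta-d_+\ell}$ if all $E_j\cdot\beta=0$, and to zero otherwise. The phase is $\la$ times a series over $\cO$, so the conjugate of $\la^{1/2}\langle g\rangle_\varphi$ reduces to $g(0)$. Therefore $\la^{1/2}\bar\rho_+^0\Up\alpha$ reduces to $v^+(\alpha)$.

On $X_-$ we have $M_{X_-}(\tau^0)\la^{1/2}\rho_-^0\Up\alpha=I(\alpha)|_{X_-}$. The right-hand side is defined over $\cO$ by \eqref{e:bessel}, because $\la^db_{-d}(w_-)=1+O(\la^{-1})$. By induction on $\beta$, the base point, the vectors $\la^{1/2}\rho^0_-\Up\alpha$ and the based theory of $X_-$ are defined over $\cO$. The first two reduce to $\bar\tau_-$ and $v^-(\alpha)$.

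In \eqref{e:vpm}, the class $f_\beta^-(1)$ has degree $-cd_-$. For $\beta\ne0$ and $d_-\le0$ it is $O(z^{-2})$ by Proposition~\ref{p:point}. For $d_->0$ its degree forces it to be $O(z^{-2})$, up to a multiple of $z^{-1}1$. Hence $v^-(1)=1$, and $\bar\tau_-$ is a multiple of the unit.

Finally, take $B=X_-$ and a homogeneous $\iota\in\cK$ that restricts to the diagonal. Then $\la^{1/2}\rho_-^0\Up\iota=\id+O(Q)$ is invertible over $\cO$. So $\Psi^0=(\bar\rho_+^0\Up\iota)(\rho_-^0\Up\iota)^{-1}$ is defined over $\cO$, and by Lemma~\ref{l:rigid} so is the chart. We keep only the derivations $\overline DQ\partial_Q$. They kill $y$, so their classes on $X_-$ and $X_+$ are $D$ and $f_*D$. Reduce the chart to $\Lambda$. The twists become trivial, and subtracting $\bar\tau_-$ from both base points gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Apply Proposition~\ref{p:main} to the master space of Proposition~\ref{p:W}. For $\beta\in C_+$ with all $E_j\cdot\beta=0$, the degree of $\beta-d_+\ell$ with respect to $H+mK_{X_-}$ is a fixed positive multiple of $\Theta\cdot\beta$. This gives the convergence stated after the theorem.

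Equation \eqref{e:flat} is compatibility with the quantum connection in the $\tau$- and $Q$-directions. Compatibility in the $z$-direction follows from these and homogeneity, since $f_*c_1(X_-)=c_1(X_+)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cons}]
By \eqref{e:hom}, $d\tau_+$ is a surjective ring homomorphism, and the projector $\Psi_+^\dagger\Psi_+$ at $z=0$ commutes with quantum multiplication. Together with the cycle class map, this gives (1).

For (2), invert $\Psi$ at $\tau=0$, undo the small translation, and shift by $-\tau_+(0)$. These operations use only correspondences, $\psi$-classes, gluing maps and forgetful maps. So they preserve tautological classes. Distinct curve classes of $X_+$ have distinct monomials in $\Lambda_H$, so the conclusion holds for each curve class.
\end{proof}

\section{Simple wall-crossings}\label{s:B}
In this section, we prove Theorem~\ref{t:B} by conjugating the chart of the wall.

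\subsection{The master space}
Let $X_0$ be the quotient on the wall, and let $W\to X_0$ be Thaddeus' master space. By \cite[Sections 3.5, 5.4 and 6.1]{GYY}, its fixed locus is $X_-\sqcup S\sqcup X_+$, and it satisfies (M1). The normal bundle of $S$ is $V_+\oplus V_-$, where $V_\pm$ has rank $r_\pm$ and weight $\pm1$. The contracted classes are $d_-a+d_+b$ with $d_\pm\ge0$, where $a$ and $b$ are the orbits joining $S$ to $X_-$ and to $X_+$. The contracted lines of $X_-$ and $X_+$ have the classes $a$ and $b$.

Since $r_-\ge2$, (M2) holds with $E=\emptyset$. The divisor $K_W+(1+c)X_-+(1-c)X_+$ has degree zero on $a$ and $b$. By the contraction theorem, it agrees on $X_-$, and hence on the open cell, with a pullback from $X_0$. The difference is a multiple of $X_+$ of degree zero on $b$, so it vanishes. Thus (M3) holds. The same argument shows that every divisor of degree zero on $a$ and $b$ is a pullback. Consequently, the effective classes of given $\omega$-degree lie in finitely many translates of $\mathbb Na+\mathbb Nb$.

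Proposition~\ref{p:main} gives a chart $(\tau_+,\Psi_+)$. Here $\bar\tau_-=0$. Indeed, curves of class $a$ miss a general point of $X_-$, so $f_a^-(1)$ has no component in $\CH^0$.

\subsection{The charts of the wall}
Let $\Bbbk$ be an algebraic closure of the fraction field of $\C[N_1(X_-)]$, and put $x=Q^b$. We embed $\C[N_1(W)]$ in $A=\Bbbk\lau{\la^{-1/2}}\lau x$ by
\[
Q^\beta\longmapsto Q^{\beta-d_+b}\la^{d_-}x^{d_+}.
\]
In particular, the Novikov variable of $a$ in $W$ becomes $q\la$. By homogeneity, the charts of Proposition~\ref{p:loc} are defined over $A$, and the based theory of $W$ is defined over $\Bbbk(\la)\lau x$.

On $S$, the equations $\cD_\pm I=0$ give $I(\alpha)|_S=e^{(\cS_-+\cS_+)/z}(\alpha|_S)$. By \eqref{e:shift}, we have $\cS_\pm\Av(g)=\Av(s_\pm g)$ for
\[
s_-=q\la\prod t_i^{\epsilon_i},\qquad s_+=x\prod t_i^{-\epsilon_i}.
\]
Choose a root $w_1$ of $V_-$ and expand $\alpha|_S$ in the polynomials $b_k(w_1)$. This gives $\alpha|_S=\Av(\hat\alpha)$, for a polynomial $\hat\alpha(t_1)$ independent of $\la$. So Lemma~\ref{l:gauss} applies with $s=s_-+s_+$. The amplitudes of $\Up\alpha$ and $\mathbb S_\pm\Up\alpha$ are $\hat\alpha$ and $s_\pm\hat\alpha$.

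The critical point is $\sigma_i=-\epsilon_iu$, where
\[
u+\la=s_--s_+=(-1)^{r_+}(q\la u^{-c}-xu^c).
\]
The Hessian determinant is $\pm u^{r_++r_-}(1+c(s_-+s_+)/u)$, and
\begin{equation}\label{e:chiS}
\chi(\beta)=Q^\beta\,u^{-c_1(V_-)\cdot\beta}(-u)^{-c_1(V_+)\cdot\beta}.
\end{equation}
Here a class $\beta$ of $S$ is regarded as a class of $X_-$ through \eqref{e:N1}.

At $x=0$, the critical point equation is
\[
u^c(u+\la)=(-1)^{r_+}q\la.
\]
It is irreducible over $\Bbbk(\la)$, being linear in $\la$ with coprime coefficients. The chart of $S$ uses the root $-\la+O(1)$. The other roots are $u_j+O(\la^{-1})$, for $1\le j\le c$.

Let $\mathbb K\subset\Bbbk\lau{\la^{-1/2}}$ be generated over $\Bbbk(\la)$ by the first root and the square root of its Hessian determinant. By Hensel's lemma, the critical point is defined over $\mathbb K\fm x$. Since $S$ has no contracted curves, $M_S(\tau^0)=e^{\tau^0/z}$. So \eqref{e:gauss}, \eqref{e:nilp}, \eqref{e:span} and Lemma~\ref{l:rigid} show that the chart of $S$ is defined over $\mathbb K\lau x$. For each $j$, choose an embedding $\mathbb K\to\Bbbk\lau{\la^{-1/2}}$ over $\Bbbk(\la)$ that sends the first root to $u_j+O(\la^{-1})$. It gives a new chart $\rho_j$ from $W$ to $S$.

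Take $\partial=[X_-]Q\partial_Q$ in Lemma~\ref{l:desc}(1), and work modulo $x$. The operator $L$ is zero for the chart of $X_+$ from Proposition~\ref{p:loc}. For the $c+1$ charts of $S$, it is $\la+u$ plus a nilpotent operator. These $c+2$ scalars are distinct. So each $\rho_j$ factors through $\rho_-$, and Lemma~\ref{l:desc}(2) gives a chart from $X_-$ to $S$.

Let $\cO'\subset A$ consist of the power series in $x$ whose constant term lies in $\Bbbk\fm{\la^{-1/2}}$. It maps to $\Bbbk$ by setting $x=0$ and then $\la=\infty$. The data of $X_-$ in Step~4 of Proposition~\ref{p:main} lie over $\cO'$ and have the same reductions as there. At $x=0$, the phase for $\rho_j$ is, up to a constant,
\[
\sum_i\sigma_i(e^{\xi_i}-1-\xi_i)+(\la+u)(e^\eta-1-\eta),\qquad\eta=\sum\epsilon_i\xi_i.
\]
Substitute $\eta=\la^{-1/2}\eta'$. The phase becomes regular at $\la=\infty$. Its limit is $\eta'^2/2$ plus the restriction of the first sum to $\eta=0$. This restriction is nondegenerate, because $\sum\sigma_i^{-1}=c/u_j\ne0$.

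Hence the base point of $S$ and the vectors $\la^{1/2}\rho_j^0\Up\alpha$ are defined over $\cO'$. Call the reductions of these vectors $v^j(\alpha)$. As in Step~4, we obtain a chart $(\zeta_j,\Psi_j)$ between the untwisted theories of $X_-$ and $S$, with
\[
\Psi_j^0v^-(\alpha)=v^j(\alpha).
\]
By \eqref{e:nilp}, if $\alpha|_S=\sum_l\alpha_l\la^l$, then
\begin{equation}\label{e:vj}
v^j(\alpha)|_{z=0}=\kappa_j\sum_l\alpha_l\big((-u_j)^l+\text{terms in }\CH^{\ge1}(S)\big),
\end{equation}
where $\kappa_j$ is a nonzero constant times $u_j^{-(r_++r_--1)/2}$.

The class $\overline D$ has weight $-D\cdot a$ on $S$. So for the derivation $\overline DQ\partial_Q$, the scalar part of $\xi^S$ is $(D\cdot a)(s_--s_+-\la)=(D\cdot a)u$. It reduces to $DQ\partial_Q(cu_j)$. We remove it by adding $cu_j\cdot1$ to $\zeta_j$.

The initial data of $\Psi_+$ and of the $\Psi_j$ are homogeneous and lie over $\C[q^{\pm1/2c}]$. The Novikov monomials of $X_+$ and $S$ lie in $\mathrm{NE}(X_-)+\frac1{2c}\Z a$ by \cite[Section 5.4]{GYY}. So the recursion in Lemma~\ref{l:rigid} gives the assertions of Theorem~\ref{t:B} on coefficients and homogeneity. Compatibility with the connections follows as in Theorem~\ref{t:A}.

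\subsection{Completeness}
For a divisor $D$ with $D\cdot a=1$, the operators $L$ of $\Psi_+,\Psi_1,\dots,\Psi_c$ are $0,u_1,\dots,u_c$ plus operators that raise codimension. By Lemma~\ref{l:desc}(1), these charts are mutually orthogonal. Thus $\Psi=(\Psi_+,\Psi_1,\dots,\Psi_c)$ satisfies $\Psi\Psi^\dagger=\id$.

\begin{lemma}\label{l:inj}
At $z=0$, the map $\Psi^0$ is injective on $\CH(X_-\times B)[q^{\pm1/2c}]$ for every $B$.
\end{lemma}
\begin{proof}
Let $\cK'\subset\cK$ consist of the classes with $\deg_\la(\alpha|_S)<r_-$. The classes of $\cK$ that vanish on $X_-$ restrict on $S$ to all multiples of $e_T(V_-)$. By division with remainder, $\cK'\to\CH(X_-\times B)$ is surjective. We have $v^-(\alpha)=\alpha|_{X_-}+O(q)$, and the correction lowers codimension. So $v^-$ is surjective on $\cK'[q^{\pm1/2c}]$ at $z=0$. It remains to show that a homogeneous $\alpha\in\cK'[q^{\pm1/2c}]$ is zero if $v^+(\alpha)$ and all $v^j(\alpha)$ vanish at $z=0$.

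Suppose $\alpha\ne0$, and let $\alpha'$ be its component of least equivariant codimension $n$. We have $v^+(\alpha)=\alpha|_{X_+}+O(q^{-1})$, and the correction raises codimension. Hence $\alpha'|_{X_+}=0$, and so $e_T(V_+)$ divides $\alpha'|_S$. If $\alpha'|_S=0$, then $\alpha'$ is pushed forward from $X_-$, and it vanishes by \eqref{e:K}. Thus $\alpha'|_S\ne0$.

Write $\alpha|_S=\sum\alpha_l\la^l$, and let $m$ be the least codimension occurring in the $\alpha_l$. Divisibility by $e_T(V_+)$ gives $n\ge m+r_+$.

Let $G(\la)$ be the part of $\alpha|_S$ whose coefficients have codimension $m$. By \eqref{e:vj}, $G(-u_j)=0$ for all $j$. So $G=(\la^c\pm q)G_1$, with $G_1\ne0$ and $\deg G_1<r_+$. The lowest power of $\la$ in $G$ is therefore less than $r_+$. This gives $n<m+r_+$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
The idempotent $\id-\Psi^\dagger\Psi$ is killed by $\Psi$. By Lemma~\ref{l:inj} with $B=X_-$, it vanishes at $p=\tau=z=0$, and hence it vanishes identically. So $\Psi$ is a symplectic isomorphism, and each of its components exhibits a summand. This gives the formula for $\Om^{X_-}_\tau$. By \eqref{e:hom}, the differential of $(\tau_+,\zeta_1,\dots,\zeta_c)$ is $\Psi(1)^{-1}\star\Psi$ at $z=0$, so it is invertible. Finally, $p$ only records the $\omega$-degree, and we set $p=1$.
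\end{proof}

\end{document}
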